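\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}

\title[Return times and double recurrence]{Return times and double recurrence for multi-parameter ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bourgain's return times theorem, and Rudolph's extension of it to any number of terms, hold for averages over rectangles in $\Z^d$ whose sides tend to infinity independently. More generally, on a countable abelian group the multi-term theorem holds along an asymptotically invariant family of averages if and only if the pointwise ergodic theorem for bounded functions does. For two terms the same is true on every countable amenable group, and we also treat random walks on non-amenable groups. The main new ingredient is a weak compactness argument which replaces the covering lemmas of earlier proofs. Double recurrence behaves differently: we construct a F\o lner sequence in $\Z$ along which the pointwise ergodic theorem and all return times theorems hold, while the bilinear averages of a bounded function diverge almost everywhere.
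\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. By a $G$-system we mean a probability space $(X,\mu)$ with a measure-preserving action $(T^v)_{v\in G}$. For $G=\Z$ and bounded functions, Bourgain found two bilinear extensions of Birkhoff's theorem. The double recurrence theorem \cite{B90} says that
\begin{equation}\label{e.double}
\frac1N\sum_{n=1}^N f_1(T^nx)f_2(T^{-n}x)
\end{equation}
converges for almost every $x$. The return times theorem \cite{B88,BFKO} concerns two systems and the averages
\begin{equation}\label{e.return}
\frac1N\sum_{n=1}^N f_1(T_1^nx_1)f_2(T_2^nx_2).
\end{equation}
These converge for almost every $x_1$ and almost every $x_2$, and the point of the theorem is that the exceptional set of $x_1$ can be chosen before the second system is known. Rudolph \cite{R98} extended this to any number of systems. Variation-norm estimates for \eqref{e.double} were proved by Do--Oberlin--Palsson \cite{DOP} and, with the optimal exponent, by Becker--Durcik \cite{BD}. Demeter--Lacey--Tao--Thiele \cite{DLTT} studied \eqref{e.return} by related time-frequency methods, and Krause \cite{K} gave a common treatment of the two theorems.

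All of these results concern nested intervals. In the linear theory nestedness is unnecessary: by theorems of Dunford \cite{D} and Zygmund \cite{Z}, one may average over rectangles whose sides grow at unrelated rates. This has recently been extended to polynomial orbits \cite{BMSW,HKLMSW}. In this paper we ask what becomes of Bourgain's bilinear theorems when nestedness is given up.

We need some terminology. An \emph{averaging family} on $G$ consists of finitely supported probability measures $(\rho_i)_{i\in I}$, with $I$ countable, and of nonempty sets $I\supset I_1\supset I_2\supset\cdots$. Numbers $(a_i)_{i\in I}$ are said to converge if $\sup_{i,i'\in I_s}|a_i-a_{i'}|\to0$ as $s\to\infty$. We say that the \emph{$k$-term return times theorem} holds along the family, with exponents $p_1,\dots,p_k$, if the following is true.

\begin{quote}
For every system $X_1$ and $f_1\in L^{p_1}(X_1)$ there is a set $X_1'\subset X_1$ of full measure such that for every $x_1\in X_1'$, every system $X_2$ and $f_2\in L^{p_2}(X_2)$ there is a set $X_2'\subset X_2$ of full measure such that \dots\ for every $x_k\in X_k'$ the averages
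\[
\sum_{v\in G}\rho_i(v)\,f_1(T_1^vx_1)\cdots f_k(T_k^vx_k)
\]
converge.
\end{quote}

Thus $X_j'$ may depend on everything chosen before it, and on nothing chosen later. For $k=1$ this is the pointwise ergodic theorem.

\begin{theorem}\label{t.rectangles}
Let $d,k\ge1$ and let $1<p_1,\dots,p_k\le\infty$ satisfy $\frac1{p_1}+\dots+\frac1{p_k}<1$. Then the $k$-term return times theorem with these exponents holds for $\Z^d$-systems and the averages
\[
\frac1{N_1\cdots N_d}\sum_{v\in[1,N_1]\times\dots\times[1,N_d]}f_1(T_1^vx_1)\cdots f_k(T_k^vx_k),
\qquad \min(N_1,\dots,N_d)\to\infty.
\]
\end{theorem}

As far as we know, this is new whenever $d\ge2$ and $k\ge2$, even for bounded functions. It will follow from Theorem~\ref{t.general} below, which identifies exactly what a return times theorem requires. Call an averaging family \emph{asymptotically invariant} if
\begin{equation}\label{e.invariant}
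\lim_{s\to\infty}\ \sup_{i\in I_s}\ \sum_{v\in G}|\rho_i(uv)-\rho_i(v)|=0\qquad\text{for every }u\in G.
\end{equation}
Rectangles and F\o lner sequences are examples.

\begin{theorem}\label{t.general}
Let $(\rho_i)$ be an asymptotically invariant averaging family on a countable group $G$, and let $k\ge2$. Assume that $G$ is abelian or that $k=2$. Then the $k$-term return times theorem for bounded functions holds along $(\rho_i)$ if and only if the pointwise ergodic theorem for bounded functions holds along $(\rho_i)$.
\end{theorem}

Condition \eqref{e.invariant} forces $G$ to be amenable, but the method is not confined to such groups.

\begin{theorem}\label{t.walk}
Let $G$ be any finitely generated group, and let $\rho$ be a symmetric probability measure on $G$ whose support is finite, generates $G$ and contains the identity. Then the two-term return times theorem for bounded functions holds along the convolution powers $(\rho^{*2n})_{n\ge1}$.
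\end{theorem}

In view of the similarity between \eqref{e.double} and \eqref{e.return}, one might expect Theorem~\ref{t.general} to have a counterpart for double recurrence. It does not, even on $\Z$.

\begin{theorem}\label{t.counter}
There is a F\o lner sequence $(R_i)$ in $\Z$ with the following properties.
\begin{itemize}
\item[(a)] The pointwise ergodic theorem holds along $(R_i)$ on $L^p$ for every $p>1$. Hence the $k$-term return times theorem for bounded functions holds along $(R_i)$ for every $k$.
\item[(b)] There are an ergodic $\Z$-system and a function $f:X\to\{-1,1\}$ such that, for almost every $x$, the averages
\[
\frac1{|R_i|}\sum_{v\in R_i}f(T^vx)f(T^{-v}x)
\]
have upper limit $1$ and lower limit $-1$.
\end{itemize}
\end{theorem}

Our convergence theorems are qualitative: they give no bound on the number of fluctuations. We have also been unable to decide whether double recurrence holds over rectangles in $\Z^2$. Theorem~\ref{t.counter} shows that this cannot be deduced from asymptotic invariance and the linear theory alone.

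The closest earlier results are those of Ornstein--Weiss \cite{OW} and Zorin-Kranich \cite{ZKa}. They proved the two-term theorem on amenable groups, respectively along F\o lner sequences with a Vitali covering property and along tempered F\o lner sequences. Both arguments rest on covering lemmas of the kind that give weak type $(1,1)$ estimates, and such estimates fail for rectangles. A time-frequency approach meets a different obstacle, since the bi-parameter Carleson operator and the bi-parameter bilinear Hilbert transform are unbounded \cite{F,MPTT}.

We keep two ideas from the proof of Bourgain--Furstenberg--Katznelson--Ornstein \cite{BFKO}: a point is tested against almost every point of its own system, and functions built from the weight at two widely separated scales are compared. See also \cite{LMM,R94}. What is new is that we cover nothing. We linearize the oscillation, take a weak limit of the resulting dual functions, and observe that the pointwise ergodic theorem forces this limit to be \emph{bounded}. The limit can then be used as a test function against itself. Testing on dual functions is familiar from proofs of norm convergence, such as Walsh's \cite{W}. Our induction on the number of terms doubles the system at each step, as in Zorin-Kranich \cite{ZKc}, but needs no information about characteristic factors. The example in Theorem~\ref{t.counter} uses a bilinear form in the digits of an integer, a relative of the function $e^{ixy}$ of \cite{F,MPTT}.

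\subsection{Outline of the paper}
In Section~\ref{s.reduction} we deduce Theorems~\ref{t.rectangles} and~\ref{t.general} from a statement about generic points, Theorem~\ref{t.generic}. Section~\ref{s.induction} reduces that statement to its first case. In Section~\ref{s.criterion} we prove a criterion for almost everywhere convergence. It is used in Section~\ref{s.twoterm} to finish the proof of Theorem~\ref{t.generic}, and in Section~\ref{s.walk} to prove Theorem~\ref{t.walk}. Theorem~\ref{t.counter} is proved in Section~\ref{s.counter}.

\subsection{Notational convention}
A \emph{compact $G$-space} is a compact metrizable space on which $G$ acts on the left by homeomorphisms, written $\omega\mapsto v\omega$. Products carry the diagonal action, and invariant measures are Borel probability measures. The identity of $G$ is $e$. Elements of $L^\infty$ are represented by bounded functions. Intervals used in sums and sumsets are intervals of integers.

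\section{Reduction to generic points}\label{s.reduction}

In Sections~\ref{s.reduction}, \ref{s.induction} and~\ref{s.twoterm} we fix an asymptotically invariant averaging family along which the pointwise ergodic theorem holds for bounded functions. This loses nothing in Theorem~\ref{t.general}: the ``only if'' part follows by taking the first $k-1$ systems to be trivial.

A point $\omega$ of a compact $G$-space $\Omega$ is \emph{generic} if $\sum_v\rho_i(v)F(v\omega)$ converges for every $F\in C(\Omega)$. The limit is then $\int F\,dm_\omega$ for a probability measure $m_\omega$, which is invariant by \eqref{e.invariant}. Define recursively
\begin{align*}
\G_0(\Omega)&=\{\omega\in\Omega:\ \omega\text{ is generic}\},\\
\G_{k+1}(\Omega)&=\{\omega\in\G_0(\Omega):\ (\omega,\omega')\in\G_k(\Omega\times\Omega)\text{ for $m_\omega$-almost every }\omega'\}.
\end{align*}
Since $C(\Omega)$ is separable, $\G_0(\Omega)$ is a Borel set of full measure for every invariant measure, and $\omega\mapsto m_\omega$ is Borel on it. By induction all the sets $\G_k(\Omega)$ are Borel, and they are preserved by equivariant homeomorphisms. Note also that $\G_{k+1}(\Omega)\subset\G_1(\Omega)$ for all $k\ge0$.

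\begin{theorem}\label{t.generic}
Let $k\ge0$, and if $k\ge1$ assume that $G$ is abelian. Let $\Omega$ and $Y$ be compact $G$-spaces, let $\omega\in\G_{k+1}(\Omega)$, and let $\nu$ be an invariant measure on $Y$. Then $(\omega,y)\in\G_k(\Omega\times Y)$ for $\nu$-almost every $y$.
\end{theorem}

To apply this we place all systems in one compact space. Let $K=[-\infty,\infty]^2\supset\C$ and $\Omega_0=K^G$, with the action $(u\omega)(v)=\omega(vu)$. A measurable function $f$ on a system $(X,\mu)$ gives a measurable equivariant map
\begin{equation}\label{e.iota}
\iota:X\to\Omega_0,\qquad \iota(x)=(f(T^vx))_{v\in G},
\end{equation}
and $\iota_*\mu$ is invariant. Let $\tau_n:K\to\C$ be the continuous map which truncates the real and imaginary parts to $[-n,n]$.

\begin{proof}[Proof of Theorem~\ref{t.general}]
Let $\iota_j$ be the map \eqref{e.iota} associated with $f_j$. Given the earlier choices, put
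\begin{equation}\label{e.goodsets}
X_j'=\{x\in X_j:\ (\iota_1(x_1),\dots,\iota_{j-1}(x_{j-1}),\iota_j(x))\in\G_{k-j}(\Omega_0^j)\}.
\end{equation}
Suppose that $G$ is abelian. The point of the one-point space belongs to every $\G_k$. Starting from it and applying Theorem~\ref{t.generic} $k$ times, we see that each $X_j'$ has full measure.

Suppose instead that $k=2$ and $G$ is arbitrary. Once $X_1'$ is known to have full measure, the case $k=0$ of Theorem~\ref{t.generic} handles $X_2'$. So we must show that $\G_1(\Omega_0)$ has full measure for each invariant measure $\mu$. By \eqref{e.invariant}, the averages converge in $L^2(\mu)$ to the projection onto the invariant functions. Hence $m_{u\omega}=m_\omega$ for all $u$ and $\mu$-almost every $\omega$. It follows that $\int\delta_\omega\otimes m_\omega\,d\mu(\omega)$ is an invariant measure on $\Omega_0^2$. Almost every pair is generic for it, which is the required statement.

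In both cases the point $(\iota_1(x_1),\dots,\iota_k(x_k))$ is generic. Testing against the continuous function $\prod_j\tau_n(\omega_j(e))$ shows that
\begin{equation}\label{e.truncated}
\sum_v\rho_i(v)\prod_{j=1}^k\tau_n\big(f_j(T_j^vx_j)\big)\quad\text{converges for every }n.
\end{equation}
For bounded functions the truncation has no effect when $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rectangles}]
The Dunford--Zygmund theorem \cite{D,Z} states that for every $\Z^d$-system and every $f\in L^p$, $p>1$, the averages of $f$ over rectangles converge almost everywhere to the conditional expectation of $f$ on the invariant sets. So the preceding proof applies with $I=\N^d$ and $I_s=\{\min_lN_l\ge s\}$. The sets \eqref{e.goodsets} and the conclusion \eqref{e.truncated} did not require boundedness of the $f_j$.

Choose $1\le r_j<p_j$ with $\sum_j1/r_j=1$. By the Dunford--Zygmund theorem and dominated convergence for conditional expectations, we may remove a null set from $X_j'$, depending only on $f_j$, so that the following holds at each remaining point $x_j$. The averages of $|f_j|^{r_j}$ converge to a finite limit $C_j$, and the averages of $|f_j-\tau_n\circ f_j|^{r_j}$ converge to limits $\epsilon_{j,n}$ which tend to zero as $n\to\infty$. By H\"older's inequality, the difference between the full averages and those in \eqref{e.truncated} has upper limit at most
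\[
\sum_{j=1}^k\epsilon_{j,n}^{1/r_j}\prod_{l\ne j}C_l^{1/r_l}
\]
in absolute value. Letting $n\to\infty$ proves the theorem.
\end{proof}

\section{Induction on the number of terms}\label{s.induction}

In this section we prove Theorem~\ref{t.generic} assuming its case $k=0$. Let $G$ be abelian, let $k\ge1$, and suppose that the theorem holds with $k-1$ in place of $k$ for all compact $G$-spaces.

Fix $\omega\in\G_{k+1}(\Omega)$ and $(Y,\nu)$. Since $\omega\in\G_1(\Omega)$, the point $(\omega,y)$ is generic for $\nu$-almost every $y$. We may therefore define
\[
\lambda=\int_Y\delta_y\otimes m_{(\omega,y)}\,d\nu(y),
\]
a measure on the space of triples $(y,\omega',y')\in Y\times\Omega\times Y$. Each $m_{(\omega,y)}$ has first marginal $m_\omega$, so $\omega'$ has law $m_\omega$ under $\lambda$.

As $G$ is abelian, for each $u\in G$ the map $\mathrm{id}\times u$ is an equivariant homeomorphism of $\Omega\times Y$. Thus $m_{(\omega,uy)}=(\mathrm{id}\times u)_*m_{(\omega,y)}$. Since $\nu$ is invariant, $\lambda$ is preserved by the maps
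\[
(y,\omega',y')\mapsto(uy,\omega',uy'),\qquad u\in G,
\]
which fix the middle coordinate. By uniqueness of disintegration, the conditional law $\lambda_{\omega'}$ of $(y,y')$ given $\omega'$ is an invariant measure on $Y^2$ for $m_\omega$-almost every $\omega'$.

For $m_\omega$-almost every $\omega'$ we also have $(\omega,\omega')\in\G_k(\Omega^2)$. Apply the induction hypothesis to this point and to the system $(Y^2,\lambda_{\omega'})$. It gives
\[
(\omega,\omega',y,y')\in\G_{k-1}(\Omega^2\times Y^2)\qquad\text{for $\lambda_{\omega'}$-almost every }(y,y').
\]
This is a Borel condition, so it holds $\lambda$-almost everywhere. Permuting coordinates and returning to the definition of $\lambda$, we find that for $\nu$-almost every $y$,
\[
\big((\omega,y),(\omega',y')\big)\in\G_{k-1}\big((\Omega\times Y)^2\big)\qquad\text{for $m_{(\omega,y)}$-almost every }(\omega',y').
\]
That is, $(\omega,y)\in\G_k(\Omega\times Y)$. This completes the induction.

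\section{A criterion for almost everywhere convergence}\label{s.criterion}

In this section all functions are real valued. Let $(Y,\nu)$ be a probability space, and let $I\supset I_1\supset I_2\supset\cdots$ be nonempty countable sets. Let $(A_i)_{i\in I}$ be linear contractions of $L^\infty(Y)$ which have adjoints $A_i^*:L^\infty\to L^\infty$ for the pairing $\int h_1h_2\,d\nu$. Put
\[
A^\sharp h=\lim_{s\to\infty}\ \sup_{i\in I_s}|A_ih|.
\]
A \emph{dual function of level $t$} is a function of the form
\begin{equation}\label{e.dual}
c_t=\sum_{i\in I_t}A_i^*\big(1_{\{i_t=i\}}-1_{\{i_t'=i\}}\big),
\end{equation}
where $i_t,i_t':Y\to I_t$ are measurable and take finitely many values. Each dual function is bounded, but we assume no bound that is uniform in $t$.

\begin{lemma}\label{l.criterion}
Assume that
\begin{itemize}
\item[(i)] $\int A^\sharp h\,d\nu\le\|h\|_1$ for every $h\in L^\infty$;
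\item[(ii)] $\int A^\sharp c_t\,d\nu\to0$ for every sequence $(c_t)$ in which $c_t$ is a dual function of level $t$.
\end{itemize}
Then $A_ig$ converges almost everywhere for every $g\in L^\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then for some $g\in L^\infty$ and $\delta>0$,
\[
\int\sup_{i,i'\in I_t}(A_ig-A_{i'}g)\,d\nu>\delta\qquad\text{for every }t.
\]
By monotone convergence the same holds with $I_t$ replaced by a finite subset. Choose measurable $i_t,i_t'$ attaining the maximum over that subset, and let $c_t$ be given by \eqref{e.dual}. Then
\[
\int hc_t\,d\nu=\int\big(A_{i_t(y)}h(y)-A_{i_t'(y)}h(y)\big)\,d\nu(y)\qquad(h\in L^\infty).
\]
In particular $\int gc_t\,d\nu>\delta$. By dominated convergence, we also have
\begin{equation}\label{e.sharp}
\limsup_{t\to\infty}\Big|\int hc_t\,d\nu\Big|\le2\int A^\sharp h\,d\nu\qquad(h\in L^\infty).
\end{equation}

Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$ and put $\ell(h)=\lim_{t\to\mathcal U}\int hc_t\,d\nu$. This is a linear functional on $L^\infty$ with $\ell(g)\ge\delta$. By \eqref{e.sharp} and (i) we have $|\ell(h)|\le2\|h\|_1$. Hence $\ell(h)=\int hc\,d\nu$ for some $c\in L^\infty$, and $c\ne0$.

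Since $c$ and all the $c_t$ are bounded, each of them may be used as the argument of $\ell$. Thus
\[
\int c^2\,d\nu=\ell(c)=\lim_{t\to\mathcal U}\int c\,c_t\,d\nu=\lim_{t\to\mathcal U}\ell(c_t).
\]
But $|\ell(c_t)|\le2\int A^\sharp c_t\,d\nu$ by \eqref{e.sharp}, and this tends to zero by (ii). So $c=0$, a contradiction.
\end{proof}

\section{Concluding the proof of Theorem~\ref{t.generic}}\label{s.twoterm}

It remains to treat $k=0$, for an arbitrary countable group. Fix $\omega\in\G_1(\Omega)$ and $(Y,\nu)$. By the Stone--Weierstrass theorem and separability, it suffices to prove that
\[
A_ih(y)=\sum_v\rho_i(v)F(v\omega)h(vy)
\]
converges almost everywhere for each continuous $F:\Omega\to[-1,1]$ and each bounded real function $h$. We verify the hypotheses of Lemma~\ref{l.criterion}.

We have $|A_ih(y)|\le\sum_v\rho_i(v)|h(vy)|$. The right side converges almost everywhere by our standing assumption, and its limit has integral $\|h\|_1$. This gives (i).

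For (ii), note that $A_i^*\sigma(y)=\sum_u\rho_i(u)F(u\omega)\sigma(u^{-1}y)$. A dual function of level $t$ therefore has the form
\[
c_t(y)=\sum_{u\in U}F(u\omega)\kappa(u^{-1}y,u),\qquad \kappa(y,u)=\rho_{i_t(y)}(u)-\rho_{i_t'(y)}(u).
\]
Here $i_t$ and $i_t'$ take values in a finite set $J_t\subset I_t$, and $U$ is the finite union of the supports of the $\rho_i$, $i\in J_t$. Substituting $v=uw$, we obtain
\begin{equation}\label{e.twoscales}
A_ic_t(y)=\sum_{w\in G}\sum_{u\in U}\rho_i(uw)\,\kappa(wy,u)\,F(u\omega)F(uw\omega).
\end{equation}
Define a continuous function on $\Omega$ by
\[
\phi_t(\omega')=\max_{j,j'\in J_t}\Big|\sum_u\big(\rho_j(u)-\rho_{j'}(u)\big)F(u\omega)F(u\omega')\Big|.
\]
If $\rho_i(uw)$ is replaced by $\rho_i(w)$ in \eqref{e.twoscales}, the sum over $u$ is at most $\rho_i(w)\phi_t(w\omega)$ in absolute value, whatever the point $wy$ may be. Since $|\kappa|\le1$, it follows that
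\[
|A_ic_t(y)|\le\sum_w\rho_i(w)\phi_t(w\omega)+\sum_{u\in U}\sum_w|\rho_i(uw)-\rho_i(w)|.
\]
For fixed $t$, the last term converges to zero by \eqref{e.invariant}. The first term converges to $\int\phi_t\,dm_\omega$ because $\omega$ is generic. Hence
\[
A^\sharp c_t\le\int\phi_t\,dm_\omega.
\]
Finally, $0\le\phi_t\le2$, and $\phi_t(\omega')\to0$ whenever $(\omega,\omega')$ is generic. This is the case for $m_\omega$-almost every $\omega'$, so $\int\phi_t\,dm_\omega\to0$ and (ii) holds. This proves Theorem~\ref{t.generic}, and with it Theorems~\ref{t.rectangles} and~\ref{t.general}.

\section{Proof of Theorem~\ref{t.walk}}\label{s.walk}

The powers of $\rho$ need not be asymptotically invariant. As a substitute we use Rota's representation of them by a reverse martingale \cite{Ro}.

\subsection{The martingale}
Let $\Theta=(\operatorname{supp}\rho)^{\N}$, with the product measure $\P=\rho^{\N}$. If $\theta,\theta'\in\Theta$ agree beyond the $n$th coordinate, put
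\[
\alpha(\theta',\theta)=(\theta_n'\cdots\theta_1')^{-1}\,\theta_n\cdots\theta_1.
\]
This does not depend on the admissible $n$, and $\alpha(\theta'',\theta')\alpha(\theta',\theta)=\alpha(\theta'',\theta)$. Write $\E_{\theta'\sim_n\theta}$ for the average over $\theta'$ obtained from $\theta$ by resampling its first $n$ coordinates independently. For any system $(Y,\nu)$, the operator
\[
M_nh(\theta,y)=\E_{\theta'\sim_n\theta}\,h\big(\theta',\alpha(\theta',\theta)y\big)
\]
is the conditional expectation on $(\Theta\times Y,\P\times\nu)$ given $\theta_n\cdots\theta_1y$ and $\theta_{n+1},\theta_{n+2},\dots$. These $\sigma$-algebras decrease, so $M_nh$ converges almost everywhere for bounded $h$.

\subsection{The set of good points}
By \eqref{e.iota}, and by separating real and imaginary parts, we may assume that the first system is a compact $G$-space $\Omega$ with an invariant measure $\mu$, and that $f_1$ is a continuous function $F:\Omega\to[-1,1]$. Let $\omega\mapsto\mu_\omega$ be the ergodic decomposition of $\mu$. We claim that $\mu$-almost every $\omega$ has the following two properties.
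\begin{itemize}
\item[(a)] For every $\phi\in C(\Theta\times\Omega)$, the sequence $M_n\phi(\theta,\omega)$ converges for $\P$-almost every $\theta$, and the integral of its limit in $\theta$ is $\int\phi\,d(\P\times\mu_\omega)$.
\item[(b)] The sequence $\Phi_n(\theta,\omega')=M_n(F\otimes F)(\theta,\omega,\omega')$ converges for $(\P\times\mu_\omega)$-almost every $(\theta,\omega')$.
\end{itemize}
Property (b) is martingale convergence for the invariant measure $\int\delta_\omega\otimes\mu_\omega\,d\mu(\omega)$ on $\Omega^2$.

In (a), by separability it suffices to consider a single function $\phi=p(\theta)H(\omega)$, where $H$ is continuous and $p$ depends on the first $r$ coordinates. Convergence is again the martingale theorem. To identify the integral, let $QH(\omega)=\sum_v\rho(v)H(v\omega)$ and $H_p(\omega)=\int p(\theta)H(\theta_1^{-1}\cdots\theta_r^{-1}\omega)\,d\P(\theta)$. Since $\rho$ is symmetric,
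\[
\int M_n\phi(\theta,\omega)\,d\P(\theta)=Q^{2n-r}H_p(\omega)\qquad(n\ge r).
\]
The operator $Q$ is self-adjoint on $L^2(\mu)$ with spectrum in $[2\rho(e)-1,1]$, and its fixed vectors are the invariant functions. So the right side converges in $L^2(\mu)$ to $\int H_p\,d\mu_\omega=\int p\,d\P\int H\,d\mu_\omega$. This proves (a).

\subsection{Application of the criterion}
Fix $\omega$ satisfying (a) and (b), and then any system $(Y,\nu)$. On $\Theta\times Y$ define
\[
A_nh(\theta,y)=\E_{\theta'\sim_n\theta}\,F\big(\alpha(\theta',\theta)\omega\big)\,h\big(\theta',\alpha(\theta',\theta)y\big),
\]
and let $I_s=\{n\ge s\}$. Hypothesis (i) of Lemma~\ref{l.criterion} follows from $|A_nh|\le M_n|h|$.

A point of $\Theta$ and its resampled version form an exchangeable pair. Therefore
\[
A_r^*\sigma(\theta',y)=\E_{\theta''\sim_r\theta'}\,F\big(\alpha(\theta',\theta'')\omega\big)\,\sigma\big(\theta'',\alpha(\theta'',\theta')y\big).
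\]
For $n\ge r$, the average $\E_{\theta'\sim_n\theta}\E_{\theta''\sim_r\theta'}$ is the same as $\E_{\theta''\sim_n\theta}\E_{\theta'\sim_r\theta''}$. Together with the cocycle identity, this gives
\[
A_nA_r^*\sigma(\theta,y)=\E_{\theta''\sim_n\theta}\,\sigma\big(\theta'',\alpha(\theta'',\theta)y\big)\,\Phi_r\big(\theta'',\alpha(\theta'',\theta)\omega\big).
\]
Let $c_t$ be a dual function of level $t$, with indices in a finite set $J_t$. The function $\phi_t=\max_{r,r'\in J_t}|\Phi_r-\Phi_{r'}|$ is continuous on $\Theta\times\Omega$, and the last display shows that
\[
|A_nc_t(\theta,y)|\le M_n\phi_t(\theta,\omega)\qquad(n\ge\max J_t).
\]
By (a), the integral of $A^\sharp c_t$ is at most $\int\phi_t\,d(\P\times\mu_\omega)$. This tends to zero by (b), so hypothesis (ii) holds.

Now let $g$ be a bounded real function on $Y$. By Lemma~\ref{l.criterion}, for almost every $y$ the sequence $A_ng(\theta,y)$ converges for almost every $\theta$. By dominated convergence, so does
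\[
\int A_ng(\theta,y)\,d\P(\theta)=\sum_v\rho^{*2n}(v)F(v\omega)g(vy).
\]
This proves Theorem~\ref{t.walk}.

\section{Proof of Theorem~\ref{t.counter}}\label{s.counter}

\subsection{The F\o lner sequence}
The sets are built in stages $j=1,2,\dots$. We suppress the dependence of the parameters on $j$. At stage $j$ put $q=4j$, and let $L$ be a positive multiple of $q$ which exceeds the absolute value of every element of the sets from earlier stages. Put $E=\max(L,q^q)$, and let $W\ge2j(2q+1)E$ be a multiple of $q$. For $1\le k\le q$ define
\begin{align*}
U_k&=\Big\{W^k+\sum_{1\le i<k}r_iW^i:\ 0\le r_i<q^k\Big\},\\
V_k&=\Big\{W^{q+k}+\sum_{k<i\le q}s_iW^{q+i}:\ 0\le s_i<q^{q+1-k}\Big\},
\end{align*}
and
\[
R_{j,k}=[0,L)+U_k+V_k,\qquad P_{j,k}=[0,L)+U_k,\qquad P_{j,k}'=(-L,L)+V_k.
\]
Each of these sets is a disjoint union of intervals of length at least $L$, so each of the three families is a F\o lner sequence. The sequence $(R_i)$ consists of the $R_{j,k}$ in lexicographic order.

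\begin{proof}[Proof of Theorem~\ref{t.counter}(a)]
We use Lindenstrauss's maximal inequality \cite{L}: if a F\o lner sequence $(P_n)$ is tempered, meaning that $|\bigcup_{m<n}(P_n-P_m)|\le C|P_n|$, then the associated ergodic maximal operator is of weak type $(1,1)$, and hence bounded on $L^p$ for $p>1$.

Order the $P_{j,k}$ by increasing $j$ and then by increasing $k$. All the sets preceding $P_{j,k}$ lie in
\[
(-L,L)+\Big\{\sum_{1\le i<k}r_iW^i:\ 0\le r_i<q^{k-1}\Big\}.
\]
The union of their differences with $P_{j,k}$ therefore has at most
\[
3L(q^k+q^{k-1})^{k-1}\le3(1+1/q)^q|P_{j,k}|\le9|P_{j,k}|
\]
elements. So this sequence is tempered. The same computation applies to the $P'_{j,k}$, ordered by increasing $j$ and then by \emph{decreasing} $k$.

Each element of $R_{j,k}$ has at least $L$ representations as a sum of an element of $P_{j,k}$ and an element of $P'_{j,k}$. Also $|P_{j,k}||P'_{j,k}|=(2L-1)|R_{j,k}|$. Hence the uniform measure on $R_{j,k}$ is at most twice the convolution of the uniform measures on $P_{j,k}$ and $P'_{j,k}$. The maximal operator for $(R_i)$ is thus dominated by twice a composition of two operators bounded on $L^p$.

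The averages along $(R_i)$ converge for invariant functions and for coboundaries of bounded functions. These span a dense subspace of $L^p$ for $1<p<\infty$, so the pointwise ergodic theorem follows. The last assertion of (a) is Theorem~\ref{t.general}.
\end{proof}

\subsection{Periodic examples}
For $x\in\Sigma=\{-1,1\}^{\Z}$ put
\[
B_{j,k}(x)=\frac1{|R_{j,k}|}\sum_{v\in R_{j,k}}x(v)x(-v),
\]
and define the clopen set
\[
\mathcal E_j=\Big\{x:\ \max_kB_{j,k}(x)=1,\ \ \min_kB_{j,k}(x)\le-1+\frac1j\Big\}.
\]
Let $\M$ be the set of probability measures on $\Sigma$ which are invariant under the shift, the reflection $x\mapsto x(-\,\cdot)$ and the sign change $x\mapsto-x$. It is nonempty, compact and metrizable in the weak$^*$ topology.

\begin{lemma}\label{l.periodic}
For every $\mu\in\M$ there are $\nu_j\in\M$ such that $\nu_j\to\mu$ and $\nu_j(\mathcal E_j)\ge1-1/j$.
\end{lemma}

\begin{proof}
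Let $\psi\in\Sigma$ have law $\mu$. Let $\phi$ be the even $q$-periodic function with
\[
\phi(n)=\psi(n)\quad(0\le n\le j),\qquad \phi(2j-n)=-\psi(n)\quad(0\le n<j).
\]
Then
\begin{equation}\label{e.centers}
\phi(u)\phi(u')=
\begin{cases}
1&\text{if }u+u'\equiv0\pmod q,\\
-1&\text{if }u+u'\equiv2j\pmod q\text{ and }u\not\equiv j\pmod{2j}.
\end{cases}
\end{equation}
For $n\in\Z$ let $n_0,\dots,n_{2q}$ be the base $W$ digits of $n$ modulo $W^{2q+1}$. Define
\[
\pi(n)=\sum_{i=1}^qi\,n_in_{q+i},\qquad \xi(n)=\phi(n+\pi(n)).
\]
The sequence $\xi$ has period $W^{2q+1}$. Choose $n$ uniformly modulo this period, independently of $\psi$, and let $\nu_j'$ be the law of $\xi(n+\cdot)$. It is invariant under the shift and the sign change. Let $\nu_j\in\M$ be the average of $\nu_j'$ and its reflection. Since $\mu$ and $\mathcal E_j$ are invariant under reflection, it suffices to prove the two assertions for $\nu_j'$.

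\underline{Step 1: convergence to $\mu$.} Fix $w\ge1$. With probability at least $1-2w/W$, the function $\pi$ is constant on $[n-w,n+w]$. As $\pi(n)$ does not involve $n_0$ and $q$ divides $W$, the residue of $n+\pi(n)$ modulo $q$ is uniformly distributed. So with probability at least $1-(2w+1)/j$, the interval $n+\pi(n)+[-w,w]$ contains no multiple of $j$.

When both events occur, the restriction of $\xi(n+\cdot)$ to $[-w,w]$ is a block of $\psi$, possibly reflected and possibly multiplied by $-1$. Given $n$, it has the law that $\mu$ induces on $[-w,w]$. Hence $\nu_j'\to\mu$.

\underline{Step 2: the averages.} With probability at least $1-(2q+1)2E/W\ge1-1/j$, all the digits $n_i$ lie in $[E,W-E)$. Fix such an $n$. For $v\in R_{j,k}$ there are no carries in $n\pm v$, whose digits are $n_i\pm v_i$. Moreover $v_k=v_{q+k}=1$, while $v_i=0$ for $k<i\le q$ and $v_{q+i}=0$ for $1\le i<k$. Therefore
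\[
\pi(n+v)+\pi(n-v)=2\pi(n)+2\sum_{i=1}^qi\,v_iv_{q+i}=2\pi(n)+2k.
\]
It follows that $\xi(n+v)\xi(n-v)=\phi(u)\phi(u')$, where
\[
u=n+v+\pi(n+v),\qquad u+u'=2\big(n+\pi(n)+k\big).
\]

Choose $1\le k\le q$ with $n+\pi(n)+k\equiv0\pmod q$. By \eqref{e.centers}, $B_{j,k}(\xi(n+\cdot))=1$.

Next choose $k$ with $n+\pi(n)+k\equiv j\pmod q$. When $v_0$ runs over $[0,L)$ and the other digits of $v$ are fixed, $u$ is equidistributed modulo $q$. By \eqref{e.centers}, the product equals $-1$ except for a proportion $1/(2j)$ of the $v\in R_{j,k}$. Hence $B_{j,k}(\xi(n+\cdot))\le-1+1/j$, and $\xi(n+\cdot)\in\mathcal E_j$.
\end{proof}

\subsection{Passage to a single system}

\begin{proof}[Proof of Theorem~\ref{t.counter}(b)]
For $s\ge1$ the set
\[
\{\mu\in\M:\ \mu(\mathcal E_j)>1-1/s\text{ for some }j\ge s\}
\]
is open, because the $\mathcal E_j$ are clopen. It is dense by Lemma~\ref{l.periodic}. By Baire's theorem some $\mu$ belongs to all of these sets. Then $\limsup_j\mu(\mathcal E_j)=1$, so $\mu$-almost every $x$ lies in infinitely many $\mathcal E_j$. The same is true for almost every ergodic component of $\mu$.

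Take such a component, let $T$ be the shift, and let $f(x)=x(0)$. The averages in (b) are the numbers $B_{j,k}(x)$. They lie in $[-1,1]$, and for almost every $x$ they have upper limit $1$ and lower limit $-1$.
\end{proof}

\end{document}
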